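\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm}

\newcommand{\zz}{\mathbb{Z}}
\newcommand{\zp}{\mathbb{Z}/p\mathbb{Z}}
\newcommand{\cp}{\mathbb{C}_p}
\newcommand{\pp}{\mathbb{P}}
\newcommand{\kb}{\overline{K}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\ini}{\operatorname{in}}

\newtheorem{teo}{Theorem}[section]
\newtheorem{lema}[teo]{Lemma}
\newtheorem{coro}[teo]{Corollary}
\theoremstyle{definition}
\newtheorem{exem}[teo]{Example}
\newtheorem{rem}[teo]{Remark}

\begin{document}

\title[The $3k-4$ Conjecture Modulo a Prime]{On Pencils, Focal Curves, and the $3k-4$ Conjecture Modulo a Prime}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass{Primary 11P70; Secondary 11B13, 14H50, 14N05}

\keywords{sumset, $3k-4$ conjecture, arithmetic progression, pencil, focal curve}

\begin{abstract}
Let $p$ be a prime, let $A\subset\zp$, and write $|A+A|=2|A|+r$. Assume that $-1\leq r\leq |A|-4$ and $|A+A|\leq p-r-3$, and that the two upper bounds are not both attained. We prove that $A$ lies in an arithmetic progression with at most $|A|+r+1$ terms. This is the $3k-4$ conjecture modulo a prime, for every $p$ and with no further restriction on the density of $A$. We first construct a family of pencils in the group algebra by a $p$-adic contraction. We then show that its foci sweep out a projective curve of small degree with an automorphism of order $p$. The progression is given by the orders of vanishing at a fixed point.
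\end{abstract}

\maketitle

\section*{Introduction}

G. A. Freiman \cite{F2} proved that a set $A$ of $k$ integers whose sumset $2A:=A+A$ has at most $3k-4$ elements lies in an arithmetic progression with at most $|2A|-k+1$ terms. The same has long been expected modulo a prime $p$, provided that $2A$ leaves out enough residues. The precise statement goes back to Hamidoune, Serra and Z\'emor \cite{HSZ,SZ}, and one boundary case was corrected by Candela, Serra and Spiegel \cite[Sec. 4]{CSS}. It is known as the \emph{$3k-4$ conjecture}: if $A\subset\zp$ satisfies $|2A|=2|A|+r$ with
$$
-1\leq r\leq\min\{\,|A|-4,\ p-|2A|-3\,\},
$$
and $r$ is not equal to both terms of the minimum, then $A$ lies in an arithmetic progression with at most $|A|+r+1$ terms.

The case $r=-1$ is Vosper's theorem \cite{V}. The case $r=0$ was treated in \cite{HR}, and the case $r=1$, $p\geq 53$ in \cite{HSZ}. For general $r$, progress has followed two lines: one either asks $A$ to be sparse, or asks $|2A|/|A|$ to be close to $2$.

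Along the first line, Freiman \cite{F1} obtained the conclusion for $|2A|\leq 2.4|A|-3$ and $|A|<p/35$, and R{\o}dseth \cite{R} replaced $35$ by $10.7$. The constant $2.4$ was raised to $2.48$ in \cite{CSS}, to $2.59$ by Lev and Shkredov \cite{LSh} for $|A|<0.0045p$, and to $2.7652$ by Lev and Serra \cite{LSe} for $|A|<1.25\cdot 10^{-6}p$. The rectification theorem of Green and Ruzsa \cite{GR} reaches the constant $3$ when $|A|<10^{-215}p$.

Along the second line, Serra and Z\'emor \cite{SZ} proved the conjecture for $r<10^{-4}|A|$ and $p>2^{94}$, and Grynkiewicz \cite{G2} proved it for $r\leq 0.01|A|-3$. Candela, Gonz\'alez-S\'anchez and Grynkiewicz \cite{CGG} allow $r\leq 0.1368|A|-3$ when $|2A|\leq 3p/4$.

Here we prove the whole conjecture, in Theorem \ref{thmmain}. We deduce it from Theorem \ref{thmtrio}, which deals with three sets $A_1,A_2,A_3$ whose sum misses $0$. We replace each $A_i$ by the subspace $V_i$ it spans in the group algebra, and look for a curve in $\pp(V_1^*)$.

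Several ingredients have antecedents. Tao \cite{T} used these subspaces to prove the Cauchy--Davenport theorem. The principle that spaces with small product come from curves of small genus was developed in \cite{BSZ,BCZ,CZ}. Our pencils are modelled on those of Castelnuovo theory \cite[Ch. 3]{H}, which consist of the hyperplanes through all but two points of a basis chosen from a finite set. Recovering a curve from the foci of a family of linear spaces is the method used by Ciliberto and Sernesi \cite{CS} for Torelli's theorem. In our situation no curve is known to exist beforehand, and the work lies in producing one.

In Section 2 we attach to a generic element $u\in V_1$ a pencil $\langle u,y\rangle\subset V_1$ which has multiples in both $V_2$ and $V_3$ (Theorem \ref{thmpencil}). The $p$-adic open unit disc around $1$ contains all $p$-th roots of unity. It serves as an approximate curve, and a contraction removes the error. The same estimates show in Theorem \ref{thmfoci} that the pencil has $|A_1|-2$ distinct foci, permuted by the full symmetric group.

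In Section 3 we let $u$ vary. Differentiating twice and using this symmetry, we prove in Theorem \ref{thmcurve} that the foci sweep out a curve of small degree which is invariant under the $p$-th roots of unity. In Section 4 we read the progression from this curve. For distinct summands we get a short progression for each summand (Corollary \ref{cordist}), but we do not prove that the two differences agree.

\section{Preliminaries}

\subsection{Sumsets and Trios}

We use the following classical results. For (I) and (II) see \cite[Thms. 6.2, 8.1]{G1}; for (III) see \cite[Lem. 1.14]{F2} and \cite[Thm. 7.1]{G1}.

\begin{teo}
\label{thmclas}
Let $A,B\subset\zp$ and $E\subset\zz^d$ be finite and nonempty.
\begin{itemize}
\item[(I)] (Cauchy--Davenport) $|A+B|\geq\min\{p,|A|+|B|-1\}$.
\item[(II)] (Vosper) If $|A|,|B|\geq 2$ and $|A+B|=|A|+|B|-1\leq p-2$, then $A$ and $B$ are arithmetic progressions.
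\item[(III)] (Freiman) If $|2E|\leq 3|E|-4$, then $E$ lies in an arithmetic progression with at most $|2E|-|E|+1$ terms, and $2E$ contains one with the same difference and at least $2|E|-1$ terms.
\end{itemize}
\end{teo}

A \emph{trio} (cf. \cite{BDM}) is a triple of nonempty sets $A_1,A_2,A_3\subset\zp$ such that $0\notin A_1+A_2+A_3$. Set
$$
n_i:=|A_i|,\qquad \gamma:=p+1-n_1-n_2-n_3,\qquad m:=n_1-2.
$$
By Cauchy--Davenport, $\gamma\geq 0$. Until the end of the proof of Theorem \ref{thmtrio} we fix a trio with
\begin{equation}
\label{equhyp}
n_1\geq\gamma+3,\qquad n_2,n_3\geq\gamma+2,\qquad 2n_1\geq\gamma+9.
\end{equation}
The last inequality follows from the first one if $n_1\geq 6$. We have
\begin{equation}
\label{equnum}
m\geq\gamma+1,\qquad 2(m-2)>\gamma,\qquad p=m+1+\gamma+n_2+n_3\geq m+3\gamma+5.
\end{equation}

\subsection{The Group Algebra}

Let $\cp$ be the completion of an algebraic closure of $\mathbb{Q}_p$. Let $K$ be the completion of $\cp(T):=\cp(T_0,\ldots,T_{m+1})$ for the Gauss norm. Its residue field is $\kappa:=\overline{\mathbb{F}}_p(T_0,\ldots,T_{m+1})$. The absolute value extends uniquely to an algebraic closure $\kb$. Set
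$$
G:={\rm Gal}(\kb/K),\qquad R:=\kb[t]/(t^p-1).
$$
Vector spaces are over $\kb$, and \emph{rational} means defined over $K$. The product of two subspaces of $R$ is the span of the products of their elements.

For $B\subset\zp$, let $V_B\subset R$ be the span of the $t^\beta$ with $\beta\in B$, and set $V_i:=V_{A_i}$. Let $\tau(f)$ be the coefficient of $t^0$ in $f\in R$. The pairing $\tau(ff')$ is perfect, and $V_B^\perp$ is spanned by the $t^\beta$ with $-\beta\notin B$. The trio condition says that
$$
\tau(V_1V_2V_3)=0.
$$

\subsection{Norms and Orders}

Fix $\varpi\in\cp$ with $|p|^{1/(p-1)}<\rho:=|\varpi|<1$. Set $s:=t-1$ and $N:=(1+s)^p-1$. We identify each element of $R$ with its representative of degree less than $p$ in $\kb[s]$. For $F=\sum F_js^j\in\kb[s]$ put
$$
\|F\|:=\max_j|F_j|,\qquad |F|_\rho:=\max_j|F_j|\rho^j.
$$
Both norms are multiplicative on $\kb[s]$.

If $F\neq 0$, its \emph{order} $\ord F$ is the least $j$ with $|F_j|=\|F\|$. Orders add under multiplication of polynomials. The \emph{initial form} $\ini(F)\in\overline{\kappa}[\zeta]$, defined up to a scalar, is the reduction of $F(\varpi\zeta)/\lambda$, where $|\lambda|=|F|_\rho$. From the definitions,
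\begin{equation}
\label{equini}
|F|_\rho\geq\rho^{\ord F}\|F\|,\qquad \deg\ini(F)\leq\ord F.
\end{equation}
If $|z|=\rho$, then $|F(z)|\leq|F|_\rho$, with equality if and only if $\ini(F)$ does not vanish at the reduction of $z/\varpi$.

The polynomial $N$ is monic, reduces to $s^p$, and has $|N|_\rho=\rho^p$. So the quotient and the remainder of $F$ on division by $N$ have norm $\|\cdot\|$ at most $\|F\|$. If $\ord F<p$, the remainder has the same norm $\|\cdot\|$ and the same order as $F$.

Part (I) of the next lemma is the fact behind Chebotar\"ev's theorem on roots of unity (cf. \cite{Fr}).

\begin{lema}
\label{lemord}
Let $B\subset\zp$ have $b\geq 1$ elements.
\begin{itemize}
\item[(I)] $V_B$ has a basis $e_0,\ldots,e_{b-1}\in\zz_{(p)}[s]$ with $e_j\equiv s^j\bmod s^b$. A nonzero $f=\sum c_je_j$ has $\|f\|=\max|c_j|$, and its order is the least $j$ attaining this maximum. In particular, $\ord f<b$.
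\item[(II)] The nonzero rational elements of a rational subspace of $R$ of dimension $d$ have exactly $d$ distinct orders.
\end{itemize}
\end{lema}

\begin{proof}
Represent $B$ in $\{0,\ldots,p-1\}$. The matrix $\big(\binom{\beta}{j}\big)_{\beta\in B,\,0\leq j<b}$ has determinant $\pm\prod_{\beta<\beta'}(\beta'-\beta)/\prod_{j<b}j!$, which is a unit of $\zz_{(p)}$. This gives the basis. The rest of (I) holds because $c_j$ is the coefficient of $s^j$ in $f$.

For (II), take a matrix whose rows form a rational basis, and multiply it by the inverse of a $d\times d$ submatrix whose determinant has the largest absolute value. The new matrix is integral and contains an identity block. So the reduction of the subspace is a $d$-dimensional subspace of $\kappa[s]$, which has $d$ orders of vanishing at $s=0$.
\end{proof}

If $b\geq m$, we set $V_B^\flat:=\langle e_0,\ldots,e_{m-1}\rangle$. From now on, $e_0,\ldots,e_{m+1}$ denotes the basis of $V_1$.

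\subsection{The Generic Element}

Set
$$
u:=\sum_{j=0}^{m}\varpi^{m-j}T_je_j+T_{m+1}e_{m+1}\in V_1.
$$
This is a generic point of $V_1$ over $\cp$. It has $\|u\|=1$, $\ord u=m$, $|u|_\rho=\rho^m$ and
$$
\ini(u)=h:=T_0+T_1\zeta+\ldots+T_m\zeta^m.
$$
The general polynomial $h$ is irreducible and separable over $\kappa$, with Galois group $\mathfrak{S}_m$. Let $\zeta_1,\ldots,\zeta_m$ be its roots. Then $u$ has exactly $m$ roots $z_1,\ldots,z_m$ in the disc $|s|\leq\rho$, and $z_k/\varpi$ reduces to $\zeta_k\neq0$. The roots of $N$ have absolute value at most $|p|^{1/(p-1)}<\rho$, so $u$ is a unit of $R$.

\begin{lema}
\label{lemeval}
The following hold:
\begin{itemize}
\item[(I)] If $F\in K[s]$ and $\ord F<m$, then $|F(z_k)|=|F|_\rho\geq\rho^{\ord F}\|F\|$ for every $k$.
\item[(II)] Evaluation at $z_1,\ldots,z_m$ is an isomorphism $V_B^\flat\to\kb^m$, and for $f\in V_B^\flat$
$$
\max_k|f(z_k)|=|f|_\rho\geq\rho^{m-1}\|f\|.
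$$
\item[(III)] If the class of $F\in\kb[s]$ in $R$ lies in $uV_1^\perp$, then $|F(z_k)|\leq\rho^p\|F\|$ for every $k$.
\end{itemize}
\end{lema}

\begin{proof}
In (I) and (II) the initial form has degree less than $m$, by (\ref{equini}). So it does not vanish at all the $\zeta_k$. If it has coefficients in $\kappa$, it vanishes at none of them, since $h$ is irreducible. Both items follow.

For (III), write $F=uf+Nq$ with $f\in V_1^\perp$. If $f\neq 0$, then $\ord(uf)\leq m+(p-n_1-1)<p$. So the common remainder of $F$ and $uf$ has norm $\|f\|$, and $\|f\|\leq\|F\|$. Thus $\|q\|\leq\|F\|$, while $F(z_k)=N(z_k)q(z_k)$.
\end{proof}

We will repeatedly meet the constant
$$
\eta:=\rho^{\,p+1-m-2\gamma},
$$
which is smaller than $\rho$ by (\ref{equnum}).

Finally, set $Q_2:=V_3^\perp/uV_2$ and $Q_3:=V_2^\perp/uV_3$. Both have dimension $m+1+\gamma$, and
$$
(f\,|\,f'):=\tau(ff'/u)
$$
is a perfect pairing between them. Products in $V_1V_i$ will often be regarded in $Q_i$, for $i=2,3$. The identity used throughout is
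\begin{equation}
\label{equsym}
(av\,|\,bw)=(bv\,|\,aw)\qquad\text{for } a,b\in V_1,\ v\in V_2,\ w\in V_3.
\end{equation}

\section{Pencils via $p$-adic Approximation}

In this section we look for $y\in V_1$, independent of $u$, such that $y/u$ is also a ratio of two elements of $V_2$, and of two elements of $V_3$. The simplest case shows what to expect.

\begin{exem}
Let $A_1=\{0,\ldots,m+1\}$, and let $A_2,A_3$ be intervals. Then $u$ is a polynomial of degree $m+1$, with one further root $z_0$. Take $y=u/(s-z_0)$. The ratio $y/u$ has degree one, so it occurs in $V_2$ and in $V_3$. The pencil $\langle u,y\rangle$ is cut out of $V_1$ by evaluation at $z_1,\ldots,z_m$. As $u$ varies, these $m$ linear forms move along the rational normal curve.
\end{exem}

In general, evaluation at $z_k$ respects products in $R$ only up to an error of size $\rho^p$. This turns out to be accurate enough.

Call $y\in V_1$ \emph{admissible} if $y=e_{m+1}+b$ with $b\in V_1^\flat$ rational and $|b|_\rho\leq\rho^{m+1}$. Then $\|b\|\leq\rho^2$, so
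$$
\|y\|=1,\qquad |y|_\rho=\rho^{m+1},\qquad \ord y=\deg\ini(y)=m+1,\qquad V_1=\langle u,y\rangle\oplus V_1^\flat.
$$

\begin{teo}
\label{thmpencil}
There is an admissible $y$ such that, setting $x:=y/u\in R$ and
$$
W_i:=\{v\in V_i\ |\ xv\in V_i\}\qquad (i=2,3),
$$
the following hold:
\begin{itemize}
\item[(I)] $W_i$ contains a rational element $v$ with $\|v\|=1$ and $\ord v\leq\gamma$.
\item[(II)] Every nonzero $v\in W_i$ has $\|xv\|=\|v\|$ and $\ord(xv)=\ord v+1$. In particular, $\ord v\leq n_i-2$ and $xW_i\not\subset W_i$.
\end{itemize}
\end{teo}

\begin{proof}
Let $y$ be any admissible element, and let $\{i,i'\}=\{2,3\}$. Consider the pairs $(v,v^+)\in V_i\times V_i$ such that
$$
f:=yv-uv^+\in (V_{i'}^\perp)^\flat .
$$
The element $f$ always lies in $V_{i'}^\perp$, where $(V_{i'}^\perp)^\flat$ has codimension $n_i+\gamma+1$. So these pairs form a rational space of dimension at least $n_i-\gamma-1\geq 1$.

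Take a nonzero pair, and set $c:=\max\{\|v\|,\|v^+\|\}$. The products $yv$ and $uv^+$, when nonzero, have order at least $m$ and less than $p$. So the first $m$ coefficients of $f$ have absolute value less than $c$, and $\|f\|<c$ by Lemma \ref{lemord}.(I). It follows that
\begin{equation}
\label{equstep}
\|v^+\|=\|v\|,\qquad \ord v^+=\ord v+1,\qquad \ord v\leq n_i-2.
\end{equation}
With $f=0$ this proves (II), for any admissible $y$ with $W_i\neq 0$. It also shows that $v$ determines the pair. By Lemma \ref{lemord}.(II), there is a rational pair with $\|v\|=1$ and $\ord v\leq\gamma$.

As $\gamma<m$, such a pair has $\rho^\gamma\leq|v(z_k)|\leq 1$ for all $k$. Let $\delta\in V_1^\flat$ be the element with
$$
\delta(z_k)=f(z_k)/v(z_k)\qquad(1\leq k\leq m).
$$
It is unique, hence rational. Call any $\delta$ obtained in this way an \emph{$i$-correction} of $y$. Lemma \ref{lemeval}.(II) gives $\|f\|\leq\rho^{1-m}|\delta|_\rho$. So to prove (I), it suffices to find an admissible $y$ whose corrections all vanish.

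We claim that if $\delta$ is a $2$-correction of $y$ and $\delta'$ is a $3$-correction of $y'$, then $\Delta:=(y-\delta)-(y'-\delta')\in V_1^\flat$ satisfies
\begin{equation}
\label{equcontr}
|\Delta|_\rho\leq\eta\,\max\{|\delta|_\rho,|\delta'|_\rho\}.
\end{equation}
Indeed, let $f=yv-uv^+$ and $f'=y'w-uw^+$ be the relations defining them. The polynomial
$$
F:=(y-y')vw-fw+f'v
$$
has class $u(v^+w-vw^+)\in uV_1^\perp$ in $R$, and $F(z_k)=v(z_k)w(z_k)\Delta(z_k)$. By Lemma \ref{lemeval},
$$
\rho^{2\gamma}|\Delta|_\rho\leq\rho^p\|F\|\leq\rho^{p+1-m}\max\{|y-y'|_\rho,|\delta|_\rho,|\delta'|_\rho\}.
$$
As $y-y'=\Delta+\delta-\delta'$ and $\eta<1$, the claim follows.

Now put $y^{(0)}:=e_{m+1}$ and $y^{(n+1)}:=y^{(n)}-\delta_n$, where $\delta_n$ is a $2$-correction of $y^{(n)}$ for $n$ even, and a $3$-correction for $n$ odd. For $n=0$ we have $f=e_{m+1}v-uv^+-Nq$ in $K[s]$, with $\|q\|\leq 1$. Hence
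$$
|\delta_0|_\rho\leq\max\{\rho^{m+1},\rho^{p-\gamma}\}=\rho^{m+1}.
$$
Applying (\ref{equcontr}) to consecutive terms gives $|\delta_{n+1}|_\rho\leq\eta|\delta_n|_\rho$. By induction all the $y^{(n)}$ are admissible. Since $K$ is complete, they converge to an admissible $y$.

Let $\delta$ be any correction of $y$. Apply (\ref{equcontr}) to $\delta$ and to those $\delta_n$ which are of the other type, and let $n\to\infty$. We get $|\delta|_\rho\leq\eta|\delta|_\rho$, so $\delta=0$.
\end{proof}

For the remainder, fix $y$ as in the theorem, set $U:=\langle u,y\rangle$, and fix $v\in W_2$ and $w\in W_3$ as in item (I). The indices $2$ and $3$ play symmetric roles. The space $W_i$ is the kernel of the multiplication $y:V_i\to Q_i$, so (\ref{equsym}) yields
\begin{equation}
\label{equorth}
(yV_2\,|\,V_1W_3)=0,\qquad (V_1W_2\,|\,yV_3)=0.
\end{equation}

\begin{lema}
\label{lemrad}
Let $v'\in V_2$ and $w'\in V_3$ be rational, with $\|v'\|=\|w'\|=1$ and of order at most $\gamma$. Then the radical of the symmetric form $(av'\,|\,bw')$ on $V_1$ has dimension at most $2$.
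\end{lema}

\begin{proof}
If $b\in V_1^\flat$ lies in the radical, then $bv'w'\in uV_1^\perp$. Lemma \ref{lemeval} gives $|b|_\rho\leq\eta|b|_\rho$, so $b=0$.
\end{proof}

So the form $(av\,|\,bw)$ has radical $U$. The symmetric form $(a(xv)\,|\,bw)$ also has $U$ in its radical, by (\ref{equorth}). Hence there is a unique linear map $X:V_1\to V_1^\flat$ with
\begin{equation}
\label{equX}
((Xa)v\,|\,bw)=(a(xv)\,|\,bw)\qquad\text{for all } a,b\in V_1.
\end{equation}
It is rational and vanishes on $U$.

\begin{teo}
\label{thmfoci}
The map $X$ has $m$ distinct eigenvalues on $V_1^\flat$, and $G$ acts on them as the full symmetric group.
\end{teo}

\begin{proof}
Set $v^+:=xv$ and $\lambda_k:=v^+(z_k)/v(z_k)$. In $K[s]$ we have $yv=uv^++Nq$ with $\|q\|\leq 1$, while $|yv|_\rho\geq\rho^{m+1+\gamma}>\rho^p$. So $|v^+|_\rho=\rho|v|_\rho$ and, with compatible normalizations,
$$
\ini(y)\ini(v)=h\,\ini(v^+).
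$$
Since $h$ is irreducible of degree $m>\deg\ini(v)$, we get $\ini(y)=h\mu$ with $\mu\in\kappa[\zeta]$ of degree exactly one. Thus $\lambda_k/\varpi$ is integral and reduces to $\mu(\zeta_k)$.

For $a\in V_1^\flat$, equation (\ref{equX}) says that $((Xa)v-av^+)w\in uV_1^\perp$. By Lemma \ref{lemeval},
$$
|(Xa)(z_k)-\lambda_ka(z_k)|\leq\eta\max\{|Xa|_\rho,|a|_\rho\}.
$$
As $\eta<\rho$, this gives $|Xa|_\rho\leq\rho|a|_\rho$. It then shows that, in the coordinates $a(z_1),\ldots,a(z_m)$, the matrix of $X/\varpi$ is integral and reduces to ${\rm diag}(\mu(\zeta_1),\ldots,\mu(\zeta_m))$. So the characteristic polynomial of $X/\varpi$, which has coefficients in $K$, reduces to a separable polynomial with Galois group $\mathfrak{S}_m$ over $\kappa$. It is therefore separable with Galois group $\mathfrak{S}_m$ over $K$.
\end{proof}

Let $y_1,\ldots,y_m\in V_1^\flat$ be eigenvectors of $X$, with eigenvalues $x_1,\ldots,x_m$. Define $\alpha_k\in V_1^*$ by
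$$
\alpha_k(U)=0,\qquad \alpha_k(y_k)=1,\qquad \alpha_k(y_j)=0\quad (j\neq k).
$$
We call the points $\alpha_1,\ldots,\alpha_m$ of $\pp(V_1^*)=\pp^{m+1}$ the \emph{foci}. The homogeneous coordinates of a point $\alpha$ are the $\alpha(t^\beta)$ with $\beta\in A_1$. The group $G$ permutes the lines $\langle y_k\rangle$, and the foci, as $\mathfrak{S}_m$.

\section{Curves via Pencils}

We now study how the foci move with $u$. Choose a transcendence basis of $K$ over $\cp$ which contains $T_0,\ldots,T_{m+1}$. The derivations $\partial/\partial T_j$ then extend uniquely to $\kb$, and they commute with one another and with $G$. They act on $R$ and on $V_1^*$ coefficientwise, and preserve every $V_B$.

Each $a\in V_1$ is uniquely of the form $\sum a_j\,\partial u/\partial T_j$ with $a_j\in\kb$. For $a,b\in V_1$ put
$$
\partial_a:=\sum_j a_j\frac{\partial}{\partial T_j},\qquad
\partial_{ab}:=\sum_{j,j'} a_jb_{j'}\frac{\partial^2}{\partial T_j\partial T_{j'}}.
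$$
Then $\partial_au=a$ and $\partial_{ab}u=0$.

\begin{lema}
\label{lemfirst}
The following hold:
\begin{itemize}
\item[(I)] $\partial_ay\equiv Xa\bmod U$, and (\ref{equX}) remains true when $v,w$ are replaced by any $v'\in W_2$, $w'\in W_3$.
\item[(II)] The foci are algebraic over $\cp(T)$.
\item[(III)] There are linear forms $v'\mapsto v'[k]$ on $W_2$ and $w'\mapsto w'[k]$ on $W_3$, for $1\leq k\leq m$, such that $v[k]w[k]\neq 0$ and
\begin{equation}
\label{equdiag}
(y_jv'\,|\,y_kw')=
\begin{cases}
v'[k]\,w'[k] & \text{if } j=k,\\
0 & \text{if } j\neq k.
\end{cases}
\end{equation}
\end{itemize}
\end{lema}

\begin{proof}
Differentiating $yv'=u(xv')$, where $v',xv'\in V_2$, we get
$$
(\partial_ay)v'\equiv a(xv')\bmod UV_2.
$$
By (\ref{equorth}), $((\partial_ay)v'\,|\,bw')=(a(xv')\,|\,bw')$. Taking $v'=v$ and $w'=w$ gives the congruence in (I), and the rest of (I) follows.

To prove (II), let $\partial$ be any derivation of $\kb$ which vanishes on $\cp(T)$. The same computation gives $(\partial y)v\in UV_2$, so $\partial y$ lies in the radical $U$. But $\partial y\in V_1^\flat$, since $y$ is admissible. So $\partial y=0$. As the characteristic is zero, $y$ is algebraic over $\cp(T)$. By (I), so are $X$ and the foci.

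To prove (III), note that by (I) the map $X$ is self-adjoint for every form $(av'\,|\,bw')$. Its eigenvalues are distinct, which gives the case $j\neq k$. The pairings $(y_kv'\,|\,y_kw')$ on $W_2\times W_3$ do not vanish at $(v,w)$, and they all have the same rank, because $G$ is transitive on the indices. Suppose this rank is at least $2$. Then the image of $V_1W_3$ in $Q_3$ has dimension at least $2m\geq m+1+\gamma$, so it is all of $Q_3$. By (\ref{equorth}) we get $W_2=V_2$, contrary to Theorem \ref{thmpencil}.(II). So the rank is one.
\end{proof}

For $i=2,3$, let $d_i:=n_i-\dim W_i$ be the dimension of the image of $yV_i$ in $Q_i$, and set
$$
\varepsilon_i:=\gamma+1-d_i,\qquad\text{so that}\qquad \dim W_i=n_i-\gamma-1+\varepsilon_i.
$$
Let $W_i^0\subset W_i$ be the common kernel of the forms $[1],\ldots,[m]$, and let $\nu_i$ be its codimension. Up to scalars, $G$ permutes these forms as $\mathfrak{S}_m$. So $W_i^0$ is rational, and \emph{any $\nu_i$ of the $m$ forms are linearly independent}.

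\begin{lema}
\label{lemrank}
We have $\nu_i\geq\varepsilon_i+1$ for $i=2,3$.
\end{lema}

\begin{proof}
Say $i=2$, and let $v'\in W_2^0$ be rational and nonzero. By (\ref{equdiag}) the form $(av'\,|\,bw)$ vanishes, so $e_0v'w\in uV_1^\perp$. As $|e_0(z_k)|=1$, Lemma \ref{lemeval}.(III) gives
$$
|v'(z_k)|\leq\rho^{p-\gamma}\|v'\|<\rho^{m-1}\|v'\|.
$$
Hence $m\leq\ord v'\leq n_2-2$, by Lemma \ref{lemeval}.(I) and Theorem \ref{thmpencil}.(II). Therefore $\dim W_2^0\leq\max\{0,n_2-1-m\}\leq n_2-\gamma-2$.
\end{proof}

We say that the pencil \emph{extends in $V_3$} if for every $l\in\{1,\ldots,m\}$ there is $w_l\in W_3$ such that
\begin{equation}
\label{equext}
y_lw_l=0\ \text{ in } Q_3,\qquad w_l[k]\neq 0\ \text{ for all } k\neq l.
\end{equation}
Extension in $V_2$ is defined in the same way.

\begin{lema}
\label{lemdich}
If the pencil extends neither in $V_2$ nor in $V_3$, then for each $i\in\{2,3\}$ there is a set $B_i\subset\zp$ with $|B_i|=n_i-\gamma-2$ and $A_1+B_i\subset A_i$.
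\end{lema}

\begin{proof}
Let $Z_l$ be the kernel of $y_l:W_3\to Q_3$. The image of this map is orthogonal to $yV_2+\langle y_kv\ |\ k\neq l\rangle$. By (\ref{equorth}) and (\ref{equdiag}), the latter subspace of $Q_2$ has dimension $d_2+m-1$. So the codimension of $Z_l$ in $W_3$ is at most
$$
(m+1+\gamma)-(d_2+m-1)=\varepsilon_2+1.
$$

The form $[l]$ vanishes on $Z_l$, by (\ref{equdiag}). If $[k]$ is nonzero on $Z_l$ for one pair $k\neq l$, then this holds for all such pairs, by the action of $G$. A general $w_l\in Z_l$ then satisfies (\ref{equext}), contrary to the hypothesis. So $Z_l\subset W_3^0$ for all $l$, and $\nu_3\leq\varepsilon_2+1$. By symmetry and Lemma \ref{lemrank},
$$
\nu_3\leq\varepsilon_2+1\leq\nu_2\leq\varepsilon_3+1\leq\nu_3.
$$
Thus equality holds throughout. It follows that $Z_l=W_3^0$ for all $l$, and that $\dim W_3^0=n_3-\gamma-2$.

Since $V_1$ is spanned by $U$ and the $y_l$, every $\psi\in u^{-1}W_3^0$ satisfies $\psi V_1\subset V_3$. So every monomial $t^\beta$ occurring in such a $\psi$ has $A_1+\beta\subset A_3$. There are at least $\dim W_3^0$ such monomials. The same argument applies to $V_2$.
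\end{proof}

The next lemma is what forces each focus to depend on a single parameter.

\begin{lema}
\label{lemsecond}
If the pencil extends in $V_2$ or in $V_3$, then $\alpha_k(\partial_{ab}y)=0$ for all $k$ and all $a,b\in\ker\alpha_k$.
\end{lema}

\begin{proof}
We may assume (\ref{equext}). By (\ref{equsym}) and (\ref{equdiag}), for each $l$,
\begin{equation}
\label{equnet}
\text{the $m-1$ vectors $y_kw_l$, $k\neq l$, are independent and orthogonal to $yV_2+y_lV_2$.}
\end{equation}
Apply $\partial_{ab}$ to $yv'=u(xv')$, where $v'\in W_2$. By Lemma \ref{lemfirst}.(I),
\begin{equation}
\label{equsec}
(\partial_{ab}y)v'\in\big(U+\langle a,b,Xa,Xb\rangle\big)V_2.
\end{equation}
Suppose first that $a,b\in U+\langle y_l\rangle$ for some $l\neq k$. Pairing (\ref{equsec}) for $v'=v$ with $y_kw_l$ gives $\alpha_k(\partial_{ab}y)\,v[k]\,w_l[k]=0$, as desired.

By bilinearity, it remains to treat $a=y_j$ and $b=y_l$, with $j,k,l$ distinct. Suppose the assertion fails for one such triple. Since $y$ is rational and $G$ acts as $\mathfrak{S}_m$, it fails for all of them. Fix $j\neq l$, set $\sigma:=\partial_{y_jy_l}y$, and consider
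$$
\pi:Q_2\longrightarrow\kb^{m-2},\qquad \pi(f):=\big((f\,|\,y_kw_l)\big)_{k\neq j,l}.
$$
For $v'\in W_2$, the $k$-th coordinate of $\pi(\sigma v')$ is $\alpha_k(\sigma)\,w_l[k]\,v'[k]$, and $\alpha_k(\sigma)w_l[k]\neq 0$. So $\pi(\sigma W_2)$ has dimension $\min\{\nu_2,m-2\}$. Since $\pi$ kills $yV_2+y_lV_2$, (\ref{equsec}) gives $\pi(\sigma W_2)\subset\pi(y_jV_2)$. Hence
\begin{equation}
\label{equlow}
c:=\dim\pi(y_jV_2)\geq\min\{\nu_2,m-2\}.
\end{equation}

We now bound $c$ from above in two ways. First, by (\ref{equnet}) for the index $j$, the subspace $yV_2+y_jV_2$ of $Q_2$ has dimension at most $\gamma+2$. The map $\pi$ kills its subspace $yV_2+\langle y_jv\rangle$, which has dimension $d_2+1$. So
$$
c\leq\varepsilon_2.
$$
Second, $\pi(y_jv')=0$ for $v'\in W_2$, by (\ref{equdiag}), and $\pi(y_j(xv'))=x_j\pi(y_jv')=0$, by Lemma \ref{lemfirst}.(I). The space $W_2+xW_2$ is strictly larger than $W_2$, by Theorem \ref{thmpencil}.(II). So
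$$
c\leq d_2-1.
$$
The first bound and Lemma \ref{lemrank} give $c<\nu_2$. Adding the two bounds gives $2c\leq\gamma<2(m-2)$. This contradicts (\ref{equlow}).
\end{proof}

We recall the general position theorem \cite[Ch. III, \S 1]{ACGH}. Let $C\subset\pp^{m+1}$ be an irreducible nondegenerate curve of degree $\ell$ over an algebraically closed field of characteristic zero. Then the generic hyperplane meets $C$ in $\ell$ distinct points, any $m+1$ of which are linearly independent. The Galois group of these points, over the field generated by the coefficients of the hyperplane, is $\mathfrak{S}_\ell$.

\begin{teo}
\label{thmcurve}
Assume that the pencil extends in $V_2$ or in $V_3$. Let $C\subset\pp^{m+1}$ be the smallest subvariety defined over $\cp$ which contains $\alpha_1$. Then:
\begin{itemize}
\item[(I)] $C$ is an irreducible nondegenerate curve, and each focus is a generic point of it;
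\item[(II)] $\deg C\leq m+1+\gamma$;
\item[(III)] for every $p$-th root of unity $\xi$, the curve $C$ is invariant under the map which multiplies the coordinate of index $\beta\in A_1$ by $\xi^\beta$.
\end{itemize}
\end{teo}

\begin{proof}
We may assume (\ref{equext}). The variety $C$ is irreducible with generic point $\alpha_1$. The other foci are conjugate to $\alpha_1$ under $G$, so they are generic points as well.

Let $a\in\ker\alpha_k$. By Lemma \ref{lemfirst}.(I), we have $\alpha_k(\partial_by)=x_k\alpha_k(b)$ for all $b$. So differentiating $\alpha_k(u)=\alpha_k(y)=0$ shows that $\partial_a\alpha_k$ vanishes on $U$. Differentiating $\alpha_k(\partial_by)=x_k\alpha_k(b)$ for $b$ defined over $\cp$ gives
$$
(\partial_a\alpha_k)(\partial_by)+\alpha_k(\partial_{ab}y)=(\partial_ax_k)\,\alpha_k(b)+x_k\,(\partial_a\alpha_k)(b).
$$
By linearity this holds for all $b\in V_1$. For $b=y_j$ with $j\neq k$, Lemma \ref{lemsecond} reduces it to $(x_j-x_k)(\partial_a\alpha_k)(y_j)=0$. So $\partial_a\alpha_k$ is a multiple of $\alpha_k$.

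Thus the ratios of the coordinates of $\alpha_k$ are killed by a hyperplane in the span of the $\partial/\partial T_j$. These ratios are algebraic over $\cp(T)$, so they generate a field of transcendence degree at most one over $\cp$. That is, $\dim C\leq 1$. Since $\alpha_1(u)=0$ and $u$ is generic, $C$ is not a point.

Suppose that a nonzero $b\in V_1$, defined over $\cp$, vanishes on $C$. Then $b\in\bigcap\ker\alpha_k=U$, so $y=cu+c'b$ for some $c,c'\in\kb$. Hence $\partial_ay\equiv ca\bmod U$, and $X$ is scalar on $V_1^\flat$, contrary to Theorem \ref{thmfoci}. This proves (I).

To prove (II), let $\alpha_1,\ldots,\alpha_m,\alpha_{m+1},\ldots,\alpha_\ell$ be the points of $C$ on the generic hyperplane $u=0$, where $\ell=\deg C$. Set
$$
Z:=U+\langle y_m\rangle=\ker\alpha_1\cap\ldots\cap\ker\alpha_{m-1},\qquad U_j:=Z\cap\ker\alpha_j\quad(m\leq j\leq\ell).
$$
By general position, the $U_j$ are distinct planes in the three-dimensional space $Z$. Choose $b\in Z$ outside all of them. Choose also automorphisms $\theta_j$ of $\kb$ over $\cp(T)$ which fix the points $\alpha_1,\ldots,\alpha_{m-1}$ and send $\alpha_m$ to $\alpha_j$. They act on $R$ coefficientwise, fix $u$, preserve $Z$, and send $U=U_m$ to $U_j$.

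On $Z$, the quadratic form $(av\,|\,aw)$ equals $v[m]w[m]\,\alpha_m(a)^2$. Applying $\theta_j$, we get
$$
(b\,\theta_jv\,|\,b\,\theta_jw)\neq 0.
$$
If $j\neq j'$, write $b=b'+b''$ with $b'\in U_j$ and $b''\in U_{j'}$. Then $b'\theta_jv=0$ in $Q_2$ and $b''\theta_{j'}w=0$ in $Q_3$, so (\ref{equsym}) gives
$$
(b\,\theta_jv\,|\,b\,\theta_{j'}w)=0.
$$
Hence the $\ell-m+1$ vectors $b\,\theta_jv$ are independent in $Q_2$. They lie in $yV_2+y_mV_2$, which has dimension at most $\gamma+2$ by (\ref{equnet}). So $\ell\leq m+1+\gamma$.

To prove (III), let $\varphi$ be the $\kb$-algebra automorphism of $R$ with $\varphi(t)=\xi t$. It preserves $\tau$ and every $V_B$. Since $\varphi(s)-s=(\xi-1)(1+s)$ and $|\xi-1|<\rho$, every nonzero $f\in R$ satisfies
$$
\|\varphi f-f\|<\|f\|,\qquad |\varphi f-f|_\rho<|f|_\rho.
$$
Applying this to $u$, we see that $\varphi u$ is obtained from $u$ by replacing each $T_j$ by a $\cp$-linear form $T_j'$ in $T_0,\ldots,T_{m+1}$ with $|T_j'-T_j|<1$. This substitution defines an isometric automorphism $\theta$ of $K$ over $\cp$, which we extend to $\kb$. Then $\omega:=\varphi^{-1}\theta$ is a semilinear ring automorphism of $R$. It fixes $u$, preserves each $V_i$, and satisfies $\tau\omega=\theta\tau$.

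The element $\omega v$ is rational, with $\|\omega v\|=1$ and of the same order as $v$. The radical of the form $(a\,\omega v\,|\,bw)$ contains $u$. It contains $y$, because $yw\in uV_3$, and it contains $\omega y$, because $(\omega y)(\omega v)\in uV_2$. By Lemma \ref{lemrad}, $\omega y=cy+c'u$ for some scalars with $c\neq 0$. So $\omega$ preserves $U$, $W_2$ and $W_3$, and $\omega x=cx+c'$.

Now apply $\theta$ to (\ref{equX}), and use Lemma \ref{lemfirst}.(I) for $\omega v$ and $\omega w$. We get $\omega X\omega^{-1}=cX+c'$ on $V_1/U$. Therefore $\omega$ permutes the eigenlines of $X$ in $V_1/U$, and so it permutes the hyperplanes $\ker\alpha_k$. In other words, $(\theta\alpha_1)\circ\varphi$ is a focus. Since $\theta$ fixes $\cp$, the point $\theta\alpha_1$ is a generic point of $C$. So the map $\alpha\mapsto\alpha\circ\varphi$ preserves $C$.
\end{proof}

\section{The Structure of Sets with Small Sumset}

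We can now return to arithmetic progressions.

\begin{teo}
\label{thmtrio}
Let $(A_1,A_2,A_3)$ be a trio in $\zp$ which satisfies (\ref{equhyp}). Then at least one of the following holds:
\begin{itemize}
\item[(I)] $A_1$ lies in an arithmetic progression with at most $n_1+\gamma$ terms;
\item[(II)] for each $i\in\{2,3\}$, either $n_i=\gamma+2$, or $n_i=\gamma+3$ and $A_i$ is a translate of $A_1$.
\end{itemize}
\end{teo}

\begin{proof}
Suppose first that the pencil extends in $V_2$ or in $V_3$. Let $C$ be the curve of Theorem \ref{thmcurve}, of degree $\ell\leq n_1-1+\gamma<p$, and let $\overline{C}$ be its normalization. Fix a primitive $p$-th root of unity $\xi$, and let $\phi$ be the automorphism of $\overline{C}$ induced by Theorem \ref{thmcurve}.(III). Then $\phi^p$ is the identity.

As $C$ is nondegenerate, each coordinate $Y_\beta$, for $\beta\in A_1$, cuts out on $\overline{C}$ a $\phi$-invariant effective divisor of degree $\ell$. Since $0<\ell<p$, the automorphism $\phi$ has a fixed point $P$. It acts on the cotangent line at $P$ by $\xi^d$, for some $d\in\zp$. Choose $\beta_0\in A_1$ such that $Y_{\beta_0}$ does not vanish at $P$. The function $Y_\beta/Y_{\beta_0}$ vanishes at $P$ to some order $j_\beta\in\{0,\ldots,\ell\}$, and $\phi$ multiplies it by $\xi^{\beta-\beta_0}$. Comparing leading terms at $P$ gives $\beta=\beta_0+j_\beta d$. So
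$$
A_1\subset\{\beta_0,\beta_0+d,\ldots,\beta_0+\ell d\},
$$
and (I) holds.

Otherwise, take $B_2$ and $B_3$ as in Lemma \ref{lemdich}. If $n_i\geq\gamma+4$ for some $i\in\{2,3\}$, then $|B_i|\geq 2$ and
$$
|A_1+B_i|\leq n_i=|B_i|+\gamma+2\leq|A_1|+|B_i|-1.
$$
As $n_i\leq p-2$, Theorem \ref{thmclas}.(I),(II) shows that $A_1$ is an arithmetic progression. If $n_i=\gamma+3$, then $A_i$ contains a translate of $A_1$, and equals it since $n_1\geq\gamma+3$. So (I) or (II) holds.
\end{proof}

The $3k-4$ conjecture is now a matter of checking a few small cases. For these we use a standard determinant argument for rectification (cf. \cite{BLR,L}).

\begin{teo}
\label{thmmain}
Let $p$ be a prime, and let $A\subset\zp$ satisfy $|2A|=2|A|+r$ with
$$
-1\leq r\leq |A|-4\qquad\text{and}\qquad |2A|\leq p-r-3.
$$
If $r\geq 2$, assume that the two upper bounds are not both attained. Then $A$ lies in an arithmetic progression with at most $|A|+r+1$ terms, and $2A$ contains one with the same difference and at least $2|A|-1$ terms.
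\end{teo}

\begin{proof}
Set $k:=|A|$. It suffices to cover $A$ by a progression with at most $k+r+1$ terms. Indeed, after an affine transformation $A$ is then the image of a set $E\subset\{0,\ldots,k+r\}$. Since $2(k+r)=|2A|+r<p$, reduction modulo $p$ is injective on $2E$, and Theorem \ref{thmclas}.(III) gives both conclusions.

If $r=-1$, apply Vosper's theorem. So let $r\geq 0$, and consider the trio
$$
A_1=A_2=A,\qquad A_3=(\zp)\setminus(-2A).
$$
It has $\gamma=r+1$, $n_1=n_2\geq\gamma+3$ and $n_3\geq\gamma+2$. The remaining inequality in (\ref{equhyp}) reads $2k\geq r+10$, and it fails only when $(k,r)$ is $(4,0)$ or $(5,1)$.

Assume it holds, and suppose we are in case (II) of Theorem \ref{thmtrio}. Then $k=\gamma+3=r+4$, which forces $r\geq 2$. If $n_3=\gamma+2$, both upper bounds are attained, and this was excluded. If $n_3=\gamma+3$, then $p=4\gamma+8$, which is absurd. So case (I) holds, as desired.

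Finally, let $(k,r)$ be $(4,0)$ or $(5,1)$. Then $p\geq 2k+2r+3$ gives $p\geq 11$ or $p\geq 17$, respectively. Let $\Lambda\subset\zz^A$ be the lattice of vectors with coordinate sum zero; it has rank $k-1$ and covolume $\sqrt{k}$. Write $[a]$ for the basis vector of index $a$. Let $\Lambda'\subset\Lambda$ be generated by the vectors $[a]+[b]-[c]-[d]$ with $a+b=c+d$ in $\zp$. Since $p$ is odd, each of them has length at most $\sqrt{6}$.

Let $\Lambda''$ be the saturation of $\Lambda'$ in $\Lambda$. Its covolume is at least $1$, and equals $\sqrt{k}$ if its rank is $k-1$. By Hadamard's inequality,
$$
[\Lambda'':\Lambda']\leq\max\big\{6^{(k-2)/2},\ 6^{(k-1)/2}/\sqrt{k}\big\}.
$$
This bound is less than $8$ for $k=4$ and less than $17$ for $k=5$, so the index is prime to $p$. The homomorphism $\Lambda\to\zp$ induced by $[a]\mapsto a$ kills $\Lambda'$, hence it factors through the free abelian group $\Lambda/\Lambda''$.

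Fix $a_0\in A$, and let $E\subset\Lambda/\Lambda''$ be the set of classes of the $[a]-[a_0]$. It maps bijectively onto $A-a_0$, and $|2E|=|2A|$ by the definition of $\Lambda'$. By Theorem \ref{thmclas}.(III), $E$ lies in a progression with at most $k+r+1$ terms. Therefore so does $A$.
\end{proof}

\begin{rem}
The excluded case is a true exception. Both bounds are attained exactly when $|A|=r+4$ and $p=4r+11$. For $r\geq 2$ with $4r+11$ prime, the set $\{0,1,\ldots,r+1\}\cup\{r+3,2r+6\}$ attains them and lies in no progression with $|A|+r+1$ terms; see \cite[Sec. 4]{CSS} and \cite[Ex. 6]{G2}.
\end{rem}

Theorem \ref{thmtrio} also applies to distinct summands.

\begin{coro}
\label{cordist}
Let $A,B\subset\zp$ satisfy $|A+B|=|A|+|B|+r\leq p-r-3$, with $r\geq 0$ and $|A|,|B|\geq r+5$. Then $A$ and $B$ lie in arithmetic progressions with at most $|A|+r+1$ and $|B|+r+1$ terms, respectively.
\end{coro}

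\begin{proof}
The sets $A$, $B$ and $(\zp)\setminus(-(A+B))$ form a trio with $\gamma=r+1$. It satisfies (\ref{equhyp}) with either $A$ or $B$ in the first place. Case (II) of Theorem \ref{thmtrio} cannot occur, since $n_2\geq\gamma+4$.
\end{proof}

The conjecture for distinct summands in \cite{HSZ,G2} further predicts that the two progressions have the same difference, and it allows slightly smaller summands. It is known for $r\leq 0.01\min\{|A|,|B|\}-3$ by \cite{G2}. Our construction gives one curve for each summand, and we have not shown that the two curves can be identified.

\end{document}
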